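# Zariski diffuse stationary measures on compact complex surfaces with large automorphism groups are hyperbolic

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $X$ be a compact complex surface and let $\mu$ be a finitely supported probability measure on $\operatorname{Aut}(X)$ generating a non-elementary group. If $X$ is rational, assume that this group preserves a canonical volume. We prove that every ergodic $\mu$-stationary measure giving no mass to algebraic curves is hyperbolic. No parabolic element is needed, and the measure may be singular or have zero entropy. This removes the hyperbolicity hypothesis from Roda's classification.

## 1. Introduction

We prove the hyperbolicity conjecture for random dynamics on K3 surfaces, and on every compact complex surface where the acting group preserves a canonical volume.

### 1.1. Main theorem and background

**Theorem 1.1.** *Let $X$ be a compact complex surface and let $\mu$ be a probability measure on $\operatorname{Aut}(X)$ with*
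$$\int\big(\log\|f\|_{C^1}+\log\|f^{-1}\|_{C^1}\big)\,d\mu(f)<\infty .$$
*Assume that $\Gamma_\mu=\langle\operatorname{supp}\mu\rangle$ is non-elementary and preserves a canonical volume. Then every Zariski diffuse ergodic $\mu$-stationary measure is hyperbolic: its Lyapunov exponents satisfy $\lambda^+=-\lambda^->0$.*

A group is *non-elementary* if its image in $GL(H^2(X;\mathbb Z))$ contains a non-abelian free group. The surface is then projective [CD4]. A measure is *Zariski diffuse* if it gives no mass to algebraic curves. A group *preserves a canonical volume* if some non-zero meromorphic section $\Omega$ of a power $K_X^{\otimes q}$, $q\ge1$, is invariant up to constants of modulus one.

The last condition is automatic when $X$ is not rational, since $X$ is then a blow-up of a K3, Enriques or abelian surface. It also holds for the rational examples of Coble and Blanc [CD4]. We do not treat rational surfaces without such a section.

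Theorem 1.1 follows from a statement involving no random walk.

**Theorem 1.2.** *Let $\Gamma<\operatorname{Aut}(X)$ be non-elementary and preserve a canonical volume. Then no $\Gamma$-invariant probability measure on $\mathbb P(TX)$ projects to a Zariski diffuse measure on $X$.*

In particular, a Zariski diffuse invariant measure carries neither an invariant measurable line field nor an invariant measurable Hermitian metric.

Cantat and Dujardin classified invariant measures [CD2], and proved their hyperbolicity [CD3], when the group contains a parabolic element. Their proofs use the genus one fibration that such an element preserves. Roda [Ro], using the work of Brown, Eskin, Filip and Rodriguez Hertz [BEFR], classified stationary measures without parabolic elements. She assumed hyperbolicity and recorded the conjecture that it always holds. Her classification now applies to all ergodic stationary measures.

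**Corollary 1.3.** *In Theorem 1.1, assume that $\mu$ is finitely supported and that no algebraic curve is $\Gamma_\mu$-invariant. Then every ergodic $\mu$-stationary measure $\nu$ is invariant, and one of the following holds.*

1. *$\nu$ is finitely supported.*
2. *$\nu$ is hyperbolic, and its stable and unstable conditional measures are absolutely continuous measures on jointly integrable real curves.*
3. *$\nu$ is hyperbolic and absolutely continuous with respect to volume.*

We also obtain a criterion for uniform expansion that involves only the finite orbits.

**Corollary 1.4.** *In Corollary 1.3, assume also that the stabilizer of each point $x$ with finite orbit preserves no probability measure on $\mathbb P(T_xX)$. Then there are $n\ge1$ and $c>0$ such that $\int\log\|Df(v)\|\,d\mu^{*n}(f)\ge c$ for every unit tangent vector $v$.*

### 1.2. Strategy

Suppose that Theorem 1.2 fails. The exponents then vanish, and a counting argument gives two non-commuting elements close to the identity on a small ball. The use of subexponential growth with the pigeonhole principle is modelled on [HKR]. Iterated commutators then tend to the identity, as in Ghys [Gh] and, for complex surfaces, Rebelo and Roeder [RR].

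The usual way to obtain vector fields from such a sequence is to renormalize at a fixed point [Na, LR]. We have no fixed point. Instead we use Neishtadt's theorem: a map that is $e^{-t}$-close to the identity has a logarithm, up to a doubly exponentially small error. We prove that deep brackets of these logarithms cannot degenerate faster than $e^{-t^C}$. The gap between these two rates makes their jets converge to a Lie algebra.

We then show that this algebra is transitive at some point of the support of the measure. This is the step that deals with singular measures. Three alternatives remain: the algebra is of finite type, or it preserves a foliation, or its complex span contains all Hamiltonian jets. We exclude each in turn. The foliated case adapts the use of currents along stable manifolds in [CD1].

Section 2 reduces the theorems to five propositions and a lemma. Section 3 collects tools, and Sections 4–7 contain the remaining proofs.

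## 2. Preliminaries

Fix a Kähler form $\kappa$ with rational class. Except in Section 2.5, we assume that Theorem 1.2 is false. Thus $m$ is a $\Gamma$-invariant probability measure on $\mathbb P(TX)$ whose projection $\nu$ is Zariski diffuse. The letters $C$ and $c$ denote positive constants.

### 2.1. Choice of the group

We may replace $\Gamma$ by any non-elementary subgroup. By ping-pong in the hyperbolic space of $H^{1,1}(X;\mathbb R)$, we may assume that $\Gamma$ is a *Schottky group*: it is free, non-abelian and finitely generated, and its orbit map is a quasi-isometric embedding. Non-abelian finitely generated subgroups of a Schottky group are Schottky. Passing to one inside the commutator subgroup, we may assume that $\Gamma$ fixes $\Omega$.

Put $d(\gamma)=\int\gamma^*\kappa\wedge\kappa$. For a reduced word $\gamma=s_n\cdots s_1$, the Morse lemma gives
$$d(s_n\cdots s_{i+1})\le Ce^{-ci}d(\gamma).\tag{2.1}$$

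Let $\Pi(\Gamma)$ be the smallest rational subspace of $\operatorname{NS}(X)_{\mathbb R}$ containing the nef isotropic eigenvectors of the non-trivial elements of $\Gamma$. Passing to a subgroup, we assume that its dimension is minimal. Then $\Pi(\langle w,w'\rangle)=\Pi(\Gamma)$ whenever $w,w'\in\Gamma$ do not commute.

The sum of two non-proportional nef isotropic classes is big. So $\Pi(\Gamma)$ contains a class $A+E$ with $A$ ample and $E$ effective. Let $Z$ be the union of $E$ and the zeros and poles of $\Omega$. Off $Z$ we use *Darboux charts*, in which $\Omega=(dx\wedge dy)^q$. Elements of $\Gamma$ close to the identity in such a chart preserve $dx\wedge dy$.

### 2.2. Elements close to the identity

A *ball* $B$ is a closed Euclidean ball in a chart, rescaled to radius $1$. We write $B_\delta$ for the concentric open ball of radius $1+\delta$.

Suppose $a$ and $b$ are $\varepsilon$-close to the identity on $B_\delta$, and $\delta'\ge C\varepsilon$. By the Cauchy estimates, $[a,b]$ is $C\varepsilon^2/\delta'$-close to the identity on $B_{\delta-\delta'}$. Hence there is an absolute $\eta_0>0$ with the following property. If $a_0,b_0$ are $\eta_0$-close to the identity on $B_1$, then the elements
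$$a_{n+1}=[a_n,b_n],\qquad b_{n+1}=[a_n^{-1},b_n]\tag{2.2}$$
are such that $a_n,b_n$ are $e^{-2^n}$-close to the identity on $B_{1/2}$.

We call $B$ *good* for a free group if the group contains such a pair $a_0,b_0$ that does not commute. Then $a_n$ and $b_n$ never commute, their word length is $O(4^n)$, and every smaller ball is good.

We work with families indexed by $t\to\infty$. A family of numbers or norms is

- *moderate* if it is $O(e^{t^C})$ for some $C$;
- *substantial* if its inverse is moderate;
- *negligible* if it is $O(\exp(-e^{ct}))$ for some $c>0$.

A family of real-analytic functions is moderate if it has moderate bounds on a fixed complex neighbourhood. We use the following consequence of the three circles theorem repeatedly. A moderate family of holomorphic functions on $B_\delta$ that is negligible on a ball of substantial radius in $B$ is negligible on $B_{\delta/2}$, together with its derivatives.

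Let $\mathcal V(t,\delta)$ be the set of holomorphic vector fields $V$ on $B_\delta$ such that $\|V\|\le e^{-t}$ and, for some $\gamma\in\Gamma$,
$$\|\exp V-\gamma\|\le\exp(-e^{t/2})\quad\text{on }B_{\delta-e^{-t}}.$$
We call $V$ a *logarithm* of $\gamma$. These sets decrease as $t$ and $\delta$ increase.

A *deep field* is a family $W=(W_t)$ of holomorphic vector fields on a fixed $B_\delta$ of the form
$$W_t=\sum_i c_iV_i+\text{negligible},$$
where $V_i\in\mathcal V(ct,\delta)$, $c_i\in\mathbb R$, and the *weight* $\sum|c_i|$ is moderate. Deep fields form a real Lie algebra, by Lemma 3.4.

Define multilinear brackets $D_i$ in $2^i$ variables by $D_0(V)=V$ and $D_{i+1}=[D_i,D_i]$, with separate variables in the two entries. Section 4 fixes an integer $J$. A *core field* is a finite sum of fields $D_J(W^1,\dots,W^{2^J})$ with all $W^i$ deep.

Core fields are stable under brackets, under multiplication by moderate real numbers, and under reparametrizations $t\mapsto s(t)\in[t,2t]$. They are also stable under conjugation by elements of $\Gamma$ close enough to the identity on some $B_\delta$, and these elements may depend on $t$.

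### 2.3. The limit Lie algebra

**Proposition 2.1.** *For $z\in B$ and $0\le k\le10$ there is a real subspace $\mathfrak c^k(z)$ of the $k$-jets of holomorphic vector fields at $z$ with the following properties.*

(a) *Its dimension is lower semicontinuous. If the dimension is constant on a compact set $K$, then $\mathfrak c^k$ is continuous on $K$. Moreover the $k$-jet of each core field is at negligible distance from $\mathfrak c^k(z)$, uniformly on $K$.*

(b) *Each element of $\mathfrak c^k(z)$ is, up to a negligible error, the $k$-jet of a sum of brackets of core fields. For $z$ in $K$ as in (a), these fields can be built on a common $B_\delta$.*

(c) *If $\mathfrak c^1(z)=0$, then $D_J$ of any elements of $\mathcal V(t,\delta)$ has $1$-jet at most $\exp(-e^{t/100})$ at $z$, for $t\ge t_0(\delta)$. Here $t_0$ depends only on $\delta$.*

(d) *If $\mathfrak c^0(z_0)\ne0$, there are $\delta$, $C$ and a neighbourhood of $z_0$ with the following property. For all large $t$ and all $z$ in this neighbourhood, $D_{J+1}$ of some elements of $\mathcal V(t,\delta)$ has norm at least $e^{-t^C}$ at $z$.*

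Thus $\mathfrak c^k(z)$ is exactly the set of jets that core fields approximate with negligible error. It follows that $\mathfrak c^{k+1}\to\mathfrak c^k$ is onto and that $[\mathfrak c^{k+1},\mathfrak c^{k+1}]\subset\mathfrak c^k$. In a Darboux chart these jets are divergence free, by Lemma 3.4. For $K$ as in (a), we have $\gamma_*\mathfrak c^k(z)=\mathfrak c^k(\gamma z)$ if $z,\gamma z\in K$ and $\gamma\in\Gamma$ is close enough to the identity on a given $B_\delta$.

Let $\mathfrak c^k_{\mathbb C}$ be the complex span of $\mathfrak c^k$. Call $z$ *transitive* if $\mathfrak c^0_{\mathbb C}(z)=T_zX$. This is an open condition: it holds whenever $\dim\mathfrak c^0\ge3$, and $\mathfrak c^0$ is continuous on the set where its dimension is $2$.

### 2.4. Proof of Theorem 1.2

We give the proof here, postponing Propositions 2.1, 2.2, 2.4, 2.6 and 2.7, and Lemma 2.3.

**Proposition 2.2.** *There are a good ball $B$ in a Darboux chart, a transitive point $x\in\operatorname{supp}\nu$ interior to $B$, and a compact neighbourhood $K\subset B$ of $x$ in $\operatorname{supp}\nu$, with the following properties. The dimensions of $\mathfrak c^0$ and $\mathfrak c^1$ are constant on $K$, and the ball of radius $r$ about $x$ has measure at least $r^5$ for small $r$.*

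**Lemma 2.3.** *The number $\rho_k=\dim_{\mathbb C}\mathfrak c^k_{\mathbb C}(z)$ is the same at all transitive interior points. The complex minors of order $\rho_k+1$ of the $k$-jets of core fields are negligible on $B$.*

#### Alternative 1

This is the case where $\rho_{k+1}=\rho_k$ for some $k\le8$.

**Proposition 2.4.** *Alternative 1 is impossible.*

We may therefore assume $2=\rho_0<\rho_1<\dots<\rho_9$. In particular $\rho_9\ge11$. Let $\mathfrak h(z)\subset\mathfrak{sl}_2(\mathbb C)$ be the kernel of $\mathfrak c^1(z)\to\mathfrak c^0(z)$.

**Lemma 2.5.** *At a transitive interior point, $\mathfrak h$ preserves no Hermitian metric. If $\rho_1=5$, it preserves no complex line.*

*Proof.* We use the classical prolongation argument; compare [SS]. Put $\mathfrak g_0=\mathfrak c^0$ and $\mathfrak g_i=\ker(\mathfrak c^i\to\mathfrak c^{i-1})$. Elements of $\mathfrak g_i$ are Hamiltonian fields of forms of degree $i+1$. We have $\partial_e\mathfrak g_{i+1}\subset\mathfrak g_i$ for $e\in\mathfrak g_0$, and $\mathfrak g_0$ spans $\mathbb C^2$ over $\mathbb C$.

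Suppose that $\mathfrak h=\mathfrak g_1$ preserves a metric, and view $P\in\mathfrak g_2$ as a symmetric bilinear map. It maps $\mathfrak g_0\times\mathfrak g_0$ to $\mathfrak g_0$. On $\mathfrak g_0$, the form $\operatorname{Re}\langle P(e,e'),e''\rangle$ is symmetric in its first two variables and antisymmetric in its last two, so it vanishes. Hence $\mathfrak g_i=0$ for $i\ge2$. Then $\dim\mathfrak c^9\le7$, contradicting $\rho_9\ge11$.

Now let $\rho_1=5$, and form the same kernels for $\mathfrak c_{\mathbb C}$. The first is $\mathfrak{sl}_2(\mathbb C)$ and the second is non-zero. Binary forms of each degree are an irreducible $\mathfrak{sl}_2$-module. So the second kernel contains all cubic forms, and taking Poisson brackets gives all forms of higher degree. Thus $\rho_5=2+3+\dots+7=27$.

If $\mathfrak h$ preserves the line $x=0$, repeated differentiation shows that the forms in $\mathfrak g_i$ are combinations of $x^{i+1}$ and $x^iy$. Then $\dim_{\mathbb R}\mathfrak c^5\le24$, a contradiction. ∎

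#### Alternative 2

This is the case where $\rho_9\ge 11$ and $\rho_1\in\{3,4\}$.

**Proposition 2.6.** *Alternative 2 is impossible.*

#### Alternative 3

This is the remaining case, where $\rho_1=5$.

**Proposition 2.7.** *Alternative 3 is impossible.*

Since $\rho_1\le5$, this proves Theorem 1.2. ∎

### 2.5. Proofs of Theorem 1.1 and the corollaries

We use Crauel's invariance principle [Cr]: an ergodic stationary measure of a random diffeomorphism with no negative Lyapunov exponent is invariant.

*Proof of Theorem 1.1.* The function $\log|\operatorname{Jac}f|$ is integrable. It is the coboundary of a multiple of $\log\|\Omega\|$, which is finite almost everywhere. Hence $\lambda^++\lambda^-=0$.

Suppose that both exponents vanish, and choose an ergodic stationary lift $m$ to $\mathbb P(TX)$. The Cauchy estimates give the moment condition for the lifted maps. All exponents of $m$ vanish, so $m$ is invariant. This contradicts Theorem 1.2. ∎

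*Proof of Corollary 1.3.* An ergodic stationary measure that is not Zariski diffuse lives on an invariant curve, or is the uniform measure on a finite orbit [CD1]. The other measures are hyperbolic with $\lambda^++\lambda^-=0$. For hyperbolic measures with $\lambda^++\lambda^-\ge0$, and in the absence of invariant curves, the conclusion is [Ro, Theorem 1.1]. ∎

*Proof of Corollary 1.4.* Suppose the conclusion fails. Averaging along the offending vectors gives an ergodic stationary measure $m$ on $\mathbb P(TX)$ for which $\log(\|Df(v)\|/\|v\|)$ has non-positive mean. Its projection $\nu$ is invariant by Corollary 1.3. The form $\Omega$ has no zeros or poles, so the exponents of $\nu$ sum to zero.

If they vanish, $m$ is invariant by Crauel's principle. Otherwise $m$-almost every line is the stable direction for almost every future. Then $m$ is the graph of an invariant line field over $\nu$, and is again invariant. This contradicts either Theorem 1.2 or the hypothesis on finite orbits. ∎

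## 3. Tools required for the proof of Theorem 1.2

### 3.1. Good balls

**Lemma 3.1.** *Let $\Gamma'<\operatorname{Aut}(X)$ be a finitely generated non-abelian free group preserving a probability measure $m'$ on $\mathbb P(TX)$, with projection $\nu'$. Fix a finite atlas and a set $K$ with $\nu'(K)>1/2$. Then there are arbitrarily small balls, centred in $K\cap\operatorname{supp}\nu'$, that are good for $\Gamma'$.*

*Proof.* Let $\mu$ be uniform on the generators and their inverses. By symmetry, $\log(\|Df(v)\|/\|v\|)$ and $\log|\operatorname{Jac}f|$ have mean zero on each ergodic component of $m'$. So almost surely one exponent vanishes and the sum of the exponents vanishes. Hence both vanish.

Fix a small $\varepsilon>0$. Choose $N$, and then $\delta$, so that
$$\varphi(f,x)=\sup_{\operatorname{dist}(y,x)\le\delta}\log^+\max\big(\|D_yf\|,\|(D_yf)^{-1}\|\big)$$
has mean less than $\varepsilon^2N$ for $\mu^{*N}\times\nu'$. Cut a random word of large length $n$ into blocks of length $N$. By Markov's inequality there is $x\in K\cap\operatorname{supp}\nu'$ such that, with probability at least $1/2$, the sum of $\varphi$ along the orbit of $x$ is at most $\varepsilon n$.

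For such a word $\gamma$, the ball of radius $ce^{-\varepsilon n}$ about $x$ stays $\delta$-close to the orbit. On it, $D\gamma$ and its inverse are $O(e^{\varepsilon n})$, and $D^2\gamma=O(e^{2\varepsilon n})$.

By Kesten's theorem these words represent at least $e^{hn}$ elements, where $h>0$ does not depend on $\varepsilon$. Sort them by their $1$-jets at $x$, to precision $e^{-10\varepsilon n}$. There are $O(e^{C\varepsilon n})$ classes, so one class has $e^{hn/2}$ elements.

Let $\gamma_0,\gamma$ lie in this class, and put $r=e^{-6\varepsilon n}$. By Taylor's formula, $\gamma_0^{-1}\gamma$ is $O(e^{-3\varepsilon n}r)$-close to the identity on the ball of radius $r$ about $x$. These elements have length at most $2n$, and a cyclic subgroup contains at most $4n+1$ such elements. So two of them do not commute. ∎

### 3.2. Analytic curves

**Lemma 3.2.** *The measure $\nu$ gives no mass to any local complex analytic curve.*

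*Proof.* Suppose that an analytic disc has positive mass. Let $\Sigma$ be its maximal continuation, that is, its connected component in the space of irreducible germs of curves in $X$. This is a Riemann surface, and $\Sigma\to X$ is injective off a countable set.

Distinct translates of $\Sigma$ meet in countable sets. So a finite index subgroup of $\Gamma$ acts on $\Sigma$, preserving a finite measure. Since $\nu$ is Zariski diffuse, the disc lies in no algebraic curve. Hence the action is faithful and $\Sigma$ is not compact.

The automorphism groups of $\mathbb C$ and $\mathbb C^*$ are solvable. If $\Sigma$ is hyperbolic, its automorphism group acts properly, so the stabilizer of a finite measure is compact, and therefore virtually abelian. None of these groups contains a non-abelian free group. ∎

### 3.3. Approximate fixed points

Call a function *elementary* if it is bounded by a tower of exponentials of fixed height.

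**Lemma 3.3.** *Let $B$ be a compact set disjoint from $Z$. There is an elementary function $N=N(\ell)$ with the following property. Let $w,w'\in\Gamma$ be non-commuting words of length at most $\ell$, and let $z_1,\dots,z_N\in B$ have mutual distances at least $d\in(0,1/2]$. Then $w$ or $w'$ moves some $z_i$ by at least $d^N$.*

*Proof.* Spread out $X$, the generators, $A$ and $E$ to a smooth projective family $(X_s,A_s,E_s)$ defined over $\mathbb Q$, with $A_s$ ample. Choose a small compact connected neighbourhood of our parameter. Over it, choose a compact set $\mathcal K$ that contains $B$ and misses every $E_s$. We take both sets semi-algebraic over $\mathbb Q$. The action on cohomology is constant in the family.

The class of a curve in $X_s$ fixed pointwise by $w$ and $w'$ is orthogonal to $\Pi(\langle w,w'\rangle)$, and hence to $A+E$. So the curve lies in $E_s$. The common fixed points in $\mathcal K_s$ are therefore isolated. By Bézout's theorem there are fewer than $N_0(\ell)$ of them, with $N_0$ elementary.

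Let $\phi(d)$ be the minimum, over $s$ and over $d$-separated $N_0$-tuples in $\mathcal K_s$, of the largest displacement by $w$ or $w'$. We truncate $\phi$ at $1$. It is positive and non-decreasing.

Its graph is defined by a first-order formula over $\mathbb Z$ of elementary length. Quantifier elimination over $\mathbb R$ has elementary complexity [BPR]. So $P(d,\phi(d))=0$ for a non-zero integer polynomial $P$ of elementary degree and height. We may assume $P(d,0)\not\equiv0$.

Comparing $P(d,0)$ with $P(d,\phi(d))$ gives $\phi(d)\ge d^{N_1}$ for $d\le1/N_1$, with $N_1$ elementary. Monotonicity extends such a bound to $d\le1/2$, with a larger elementary exponent. ∎

### 3.4. Logarithms

We use Neishtadt's theorem [Ne] in the form given by Gelfreich and Vieiro [GV, Theorem 1]. Suppose that $f$ is holomorphic and $\varepsilon$-close to the identity on the $\delta$-neighbourhood of a set $D$, with $\varepsilon\le c\delta$. Then there is a holomorphic field $V$ on the $\delta/3$-neighbourhood with
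$$\|V\|\le C\varepsilon,\qquad\|\exp V-f\|_D\le C\varepsilon e^{-c\delta/\varepsilon}.$$
So, for large $t$, an element of $\Gamma$ that is $e^{-t-C}$-close to the identity on $B_{\delta+e^{-t/100}}$ has a logarithm in $\mathcal V(t,\delta)$.

We also use Lagrange interpolation at the integers $|k|\le Q:=\lfloor e^{t/10}\rfloor$. For a smooth function $F$, each of $F'(0)$ and $F(s)$, $|s|\le1$, equals a sum $\sum w_kF(k)$ up to an error at most $\sup_{[-Q,Q]}\|F^{(2Q+1)}\|$. The weights do not depend on $F$, and $\sum|w_k|\le CQ^2$. If $F$ is holomorphic and bounded by $1$ on $|p|\le e^{t/5}$, the error is at most $e^{-Q}$.

If $V\in\mathcal V(t,\delta)$ is a logarithm of $\gamma$, then $\exp(kV)$ and $\gamma^k$ differ by at most $\exp(-e^{t/3})$ for $|k|\le Q$, on a slightly smaller ball.

**Lemma 3.4.** *Let $V,V_1,V_2,\ldots\in\mathcal V(t,\delta)$, with $t$ large, and let $V$ be a logarithm of $\gamma$. The following hold on $B_{\delta'}$, where $\delta'=\delta-Ce^{-t/100}$, up to errors $O(\exp(-e^{t/20}))$.*

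1. *$V=\sum w_k(\gamma^k-\mathrm{id})$, with the weights for $F'(0)$. In a Darboux chart, $\operatorname{div}V=0$.*
2. *If $h$ is a product of boundedly many maps $\exp(sV_i)$ with $|s|\le1$, then $h_*V$ is a combination of elements of $\mathcal V(t-C,\delta')$ of weight at most $e^{Ct}$.*
3. *A bracket of the $V_i$ of bounded length at least $2$ is a combination of elements of $\mathcal V(3t/2,\delta')$ of weight at most $e^{Ct}$.*

*Proof.* For (1), interpolate $p\mapsto\exp(pV)$ and its Jacobian. For (2), interpolate in each time parameter. At integer times we obtain, up to the error, conjugates of $V$ by elements of $\Gamma$.

For (3), put $g(p,q)=[\exp pV_1,\exp qV_2]$ for complex $|p|,|q|\le e^{t/5}$. This map is $e^{-1.55t}$-close to the identity. The function
$$L(p,q)=\sum_k w_k\big(g(p,q)^k-\mathrm{id}\big)$$
is holomorphic and bounded, and $\partial_p\partial_qL(0,0)=\pm[V_1,V_2]$. For integers $|p|,|q|\le Q$, the value $L(p,q)$ is, up to the error, a logarithm of $[\gamma_1^p,\gamma_2^q]$ in $\mathcal V(3t/2,\delta')$, by (1). Interpolate in $p$ and $q$. Longer brackets follow by induction. ∎

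Formula (1) has the following consequence. If $\gamma=\exp Y$ on a fixed smaller ball, with $\|Y\|=O(e^{-t})$, then $V-Y$ is negligible on compact subsets of that ball.

**Lemma 3.5.** *Let $S$ be a current of finite order on an open subset of $B$, or a measure on $\mathbb P(TB)$. Assume that, for each $\delta$, it is invariant under all elements of $\Gamma$ close enough to the identity on $B_\delta$. Let $\varphi$ be the product of a moderate real-analytic function and a fixed compactly supported test form of Gevrey class $2$. Then $\langle S,\mathcal L_W\varphi\rangle$ is negligible for every deep field $W$.*

*Proof.* By linearity and reparametrization, we may take $W=V\in\mathcal V(t,\delta)$. Put $F(s)=\langle S,\exp(sV)^*\varphi\rangle$. By invariance, $F(k)-F(0)$ is negligible for $|k|\le Q$. The Gevrey estimates bound $F^{(n)}$ by a moderate multiple of $(Ce^{-t}n^2)^n$, which is negligible for $n=2Q+1$. Interpolation shows that $F'(0)$ is negligible. ∎

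## 4. Proof of Proposition 2.1

### 4.1. Outline

We show that a determinant of jets of core fields is either negligible or substantial. The reason is that a determinant visible at scale $t$ remains visible at scale $3t/2$, with a controlled loss.

### 4.2. Persistence

Write $\mathfrak l^{(i)}$ for the derived series of a Lie algebra $\mathfrak l$.

**Lemma 4.1.** *There is a function $j(n)$ with the following property. A subalgebra $\mathfrak q\subset\mathfrak l$ of codimension at most $n$ that contains some $\mathfrak l^{(i)}$ contains $\mathfrak l^{(j(n))}$.*

*Proof.* Passing to a quotient, assume that $\mathfrak l$ is solvable, and induct on $n$. Choose a term $\mathfrak a\not\subset\mathfrak q$ of the derived series with $[\mathfrak a,\mathfrak a]\subset\mathfrak q$. The subalgebra $\mathfrak q'=\mathfrak q+\mathfrak a$ has smaller codimension, so it contains $\mathfrak l^{(j(n-1))}$.

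The set $\{Y\in\mathfrak q:[Y,\mathfrak a]\subset\mathfrak q\}$ is an ideal of $\mathfrak q'$ of codimension at most $n^2+n$. It therefore contains $\mathfrak q'^{(n^2+n)}$. Take $j(n)=j(n-1)+n^2+n$. ∎

Let $J=j(n)$, where $n$ is the real dimension of the space of $10$-jets. Let $\mathfrak l$ be a real Lie algebra of formal holomorphic vector fields, and let $k\le10$. Apply Lemma 4.1 to the sum of $\mathfrak l^{(J+1)}$ and the fields in $\mathfrak l$ with zero $k$-jet. We find that
$$\mathfrak l^{(J)}\text{ and }\mathfrak l^{(J+1)}\text{ have the same }k\text{-jets}.\tag{4.1}$$
The same holds for subalgebras of the complexification of the real Lie algebra of all formal holomorphic fields.

Fix $k$ and $r$. Given a tuple $\mathbf V$ of $r2^J$ fields, split it into $r$ blocks and apply $D_J$ to each block. Let $P(\mathbf V)(z)$ be the real exterior product of the $r$ resulting $k$-jets at $z$. Define
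$$M_r(t,\delta,z)=\sup\{|P(\mathbf V)(z)|:\text{all entries of }\mathbf V\text{ lie in }\mathcal V(t,\delta)\},$$
and put $\theta(t)=\exp(-e^{t/100})$.

**Lemma 4.2.** *Let $t$ be large in terms of a lower bound for $\delta$. If $M_r(t,\delta,z)>\theta(t)$, then*
$$M_r\big(3t/2,\ \delta-Ce^{-t/100},\ z\big)\ge e^{-Ct}M_r(t,\delta,z)^C.$$

*Proof.* Regard the real Taylor coefficients of $\mathbf V$ as countably many variables, and allow them to take complex values. Let $\mathbf W$ range over tuples of brackets, of length at least $2$, in the entries of $\mathbf V$. By (4.1), if every $P(\mathbf W)$ vanishes, then $P(\mathbf V)$ vanishes.

The Nullstellensatz holds over $\mathbb C$ in countably many variables. So a power of each coordinate of $P(\mathbf V)$ lies in the ideal generated by the coordinates of finitely many $P(\mathbf W^\alpha)$. These identities involve finitely many Taylor coefficients, and those are bounded by $1$ on $B$ for large $t$. Hence
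$$|P(\mathbf V)(z)|^N\le C\max_\alpha|P(\mathbf W^\alpha)(z)|,\tag{4.2}$$
with universal constants $N$ and $C$.

Expand the entries of $\mathbf W^\alpha$ by Lemma 3.4(3) and use multilinearity. The error is much smaller than $\theta(t)^N$. ∎

### 4.3. Convergence

The conclusion of Lemma 4.2 implies its hypothesis at $3t/2$, and the losses in $\delta$ are summable. We may therefore iterate. We conclude that if $M_r(t,\delta,z)>\theta(t)$ for a single $t\ge t_0(\delta)$, then $M_r(\cdot,\delta/2,z)$ is substantial. The hypothesis is open in $z$, and the conclusion is uniform near $z$.

Let $r(z)$ be the largest $r$ such that $M_r(\cdot,\delta,z)$ is substantial for some $\delta>0$. It is lower semicontinuous. Moreover
$$M_{r(z)+1}(t,\delta,z)\le\theta(t)\qquad\text{for all }\delta>0,\ t\ge t_0(\delta).\tag{4.3}$$

Suppose $r(z)=r$ on a compact set $K$. By compactness, $M_r$ is uniformly substantial on $K$ for some $\delta$. Let $S_t(z)$ be the span of the $r$ jets given by a tuple that nearly attains $M_r(t,\delta,z)$.

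Divide (4.3) by the substantial product of these jets and use multilinearity. This shows that the $k$-jet of any core field is at negligible distance from $S_t(z)$, uniformly on $K$. In particular, $S_s(z)$ and $S_t(z)$ are at negligible distance for $s\in[t,2t]$. So $S_t(z)$ converges, with uniformly negligible error, to a subspace $\mathfrak c^k(z)$ of dimension $r$. The limit does not depend on the choices made.

For fixed $t$, the tuple chosen at $z$ also serves at nearby points of $K$. This gives continuity, and proves (a).

By (4.2), we may use the tuples $\mathbf W^\alpha$ instead of $\mathbf V$. Now $D_J$ applied to brackets of deep fields is $D_{J+1}$ applied to deep fields, and this is a bracket of two core fields. This gives (b), and gives (d) after a multilinear expansion. Finally, (c) is (4.3) with $r(z)=0$. ∎

## 5. Proofs of Proposition 2.2 and Lemma 2.3

### 5.1. Outline

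We exclude three degenerate situations on $\operatorname{supp}\nu$. If $\mathfrak c^1$ vanished on all balls, commutators would approach the identity too fast for Lemma 3.3. If only $\mathfrak c^0$ vanished, the support would have isolated points. If $\mathfrak c^0_{\mathbb C}$ had dimension one, the support would locally lie in an analytic curve.

By Lemma 3.1, choose a good ball $B$ in a Darboux chart, disjoint from $Z$ and centred in $\operatorname{supp}\nu$.

### 5.2. The space $\mathfrak c^1$ does not always vanish

Suppose that $\mathfrak c^1(z)=0$ for every $z\in\operatorname{supp}\nu\cap\operatorname{int}B$, when computed in any ball $B'\subset B$ centred at $z$. Restrict to $|z|\le3/4$. Let $e^{-\sigma_n(z)}$ be the larger of the distances from the $1$-jets of $a_n$ and $b_n$ at $z$ to the identity. We claim that, for large $n$,
$$\sigma_{n+J}(z)\ge e^{c\sigma_n(z)}.\tag{5.1}$$

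If $\sigma_n(z)=\infty$ there is nothing to prove. Otherwise rescale the ball of radius $e^{-\sigma_n/2}$ about $z$ to unit size. On it, $a_n^{\pm1}$ and $b_n^{\pm1}$ have logarithms in $\mathcal V(t,1/2)$, with $t=\sigma_n/3$. Let $H$ be the set of products of boundedly many maps $\exp(sV)$, where $|s|\le1$ and $V$ is one of these logarithms.

Say that a path $(h_u)_{0\le u\le1}$ in $H$ starting at the identity has *type $i$* if its velocity field is an integral, of bounded total mass, of fields obtained by applying $D_i$ to $H$-conjugates of the logarithms. The path $\exp(uV)$ has type $0$. Inversion and conjugation by $H$ preserve type.

Let $h_u$ and $k_u$ have type $i$, let $Y_u$ be the velocity of $h_u$, and put $\tilde k_v=h_uk_vh_u^{-1}$. The path $[h_u,k_1]$ has velocity
$$Y_u-(\tilde k_1)_*Y_u=-\int_0^1\frac{d}{dv}(\tilde k_v)_*Y_u\,dv.$$
Up to sign, the integrand is the bracket of $(\tilde k_v)_*Y_u$ with the velocity of $\tilde k_v$. So this path has type $i+1$.

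Therefore $a_{n+J}$ and $b_{n+J}$ are, up to an error $\exp(-e^{ct})$, endpoints of paths of type $J$. By Lemma 3.4(2) and Proposition 2.1(c), the velocities of these paths have $1$-jet at most $\exp(-e^{ct})$ at $z$. Their $C^2$ norms are bounded. Gronwall's lemma gives (5.1), with constants independent of $z$.

It follows that $\sigma_n(z)\ge\tau_n$, where $\tau_n$ does not depend on $z$ and eventually exceeds every elementary function of $n$.

Let $n$ be large. Suppose that some $\gamma\in\{a_n,b_n\}$ moves a point $z_n\in\operatorname{supp}\nu$ with $|z_n|\le1/2$, by $e^{-T_n}>0$. Let $N_n$ be the integer given by Lemma 3.3 for $a_{n+1},b_{n+1}$. It is elementary in $n$.

The points $\gamma^pz_n$, $0\le p<N_n$, lie in $\operatorname{supp}\nu$, and $D\gamma$ is $e^{-\tau_n}$-close to the identity at each of them. So successive steps are nearly equal, and the points are $e^{-T_n}/2$-separated. By Lemma 3.3, one of them, say $z_{n+1}$, is moved by $a_{n+1}$ or $b_{n+1}$ by $e^{-T_{n+1}}$, with
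$$T_{n+1}\le N_n(T_n+C).$$

We repeat this indefinitely. The total drift is at most $\sum N_ne^{-\tau_n}<1/4$, so the points stay in the region $|z|\le3/4$. Then $T_n$ is elementary in $n$, contradicting $T_n\ge\tau_n$.

So $a_n$ fixes $\operatorname{supp}\nu\cap\{|z|\le1/2\}$ pointwise for large $n$. This contradicts the fact that $\nu$ is Zariski diffuse.

We may thus shrink $B$ so that $\mathfrak c^1\ne0$ at an interior point of $B$ in $\operatorname{supp}\nu$. By semicontinuity there is a non-empty relatively open subset of $\operatorname{supp}\nu\cap\operatorname{int}B$ on which $\mathfrak c^1$, $\mathfrak c^0$ and $\mathfrak c^0_{\mathbb C}$ have constant dimensions, and $\mathfrak c^1\ne0$. Choose $x$ in this set with the lower bound $r^5$ on the measure of small balls. This bound holds at almost every point. Let $K$ be a compact neighbourhood of $x$ in the set. It remains to show that $x$ is transitive.

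### 5.3. The space $\mathfrak c^0$ does not vanish

Suppose $\mathfrak c^0=0$ on $K$. By Proposition 2.1(b), $\mathfrak c^1(x)$ is then a non-zero perfect subalgebra of $\mathfrak{sl}_2(\mathbb C)$. So it contains an invertible matrix $L$. There is a core field with
$$W_t(z)=L(z-x)+O(e^{t^C}|z-x|^2)+\text{negligible},$$
and this field is uniformly negligible on $K$. For $z\in K\setminus\{x\}$ close to $x$, choose $t$ with $|z-x|=e^{-2t^C}$ to get a contradiction. So $x$ is isolated in $\operatorname{supp}\nu$, which is impossible.

### 5.4. The space $\mathfrak c^0_{\mathbb C}$ is not a line

Suppose that it is a line on $K$. Let $\mathcal F_t$ be the set of functions $F=(dx\wedge dy)(W,W')$, where $W$ and $W'$ are values of $D_J$ on $\mathcal V(t,\delta)$. These functions are uniformly bounded on $B_{\delta/2}$. For suitable $\delta$ and $C$, the following hold.

(i) The functions in $\mathcal F_t$ are uniformly negligible on $K$.

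(ii) At each point $z$ of a fixed neighbourhood of $x$, some $F\in\mathcal F_t$ has $|dF(z)|\ge e^{-t^C}$.

(iii) $K$ contains $e^{t/2}$ points that are $e^{-t^C}$-separated and lie within $Ce^{-t/2}$ of $x$.

Property (i) is Proposition 2.1(a). Property (ii) follows from Proposition 2.1(d), because $[W,W']$ is the Hamiltonian field of $\pm F$ up to a negligible error. For (iii), some logarithm in $\mathcal V(t,\delta)$ has substantial value at $x$. We take the orbit of $x$ under the corresponding element of $\Gamma$.

Fix a large $t_1$ and apply (ii) at $x$. In suitable unitary coordinates $(\xi,y)$ centred at $x$, the zero set of the resulting function is a graph of small slope in a bidisc of radius $r=\exp(-t_1^{C+1})$. By (i), the part of $K$ in this bidisc lies within $\exp(-e^{ct_1})$ of the graph.

Put $b=2C+10$. We prove the following for $t=2^nt_1^{C+2}$, by induction on $n$.

> There is a holomorphic graph $y=\phi_t(\xi)$ of slope at most $1$, over a disc centred at $0$ of radius at least $r/2$, such that the points of $K$ in the bidisc over this disc lie within $e^{-t^b}$ of the graph.

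The case $n=0$ has just been shown. Assume the statement for $t$, and let $F\in\mathcal F_t$.

By (i) and (iii), the function $F(\xi,\phi_t(\xi))$ is $O(e^{-t^b})$ at $t^{b-C-1}$ points. These points are $ce^{-t^C}$-separated and lie within $Ce^{-t/2}$ of $0$. Apply Lagrange interpolation with Hermite's remainder formula. After we multiply the radius by $1-2/t$, this function and its derivative are $O(\exp(-t^{b-C-3}))$.

By (ii), at each point of the graph some $\partial_yF$ is therefore at least $ce^{-t^C}$. By compactness, $\exp(O(t^C))$ functions $F_i$ suffice for the whole graph.

We now use the corona theorem with uniform bounds [To]. If $g_i$ are holomorphic on a disc and $\varepsilon^2\le\sum|g_i|^2\le1$, then there are holomorphic $h_i$ with $\sum h_ig_i=1$ and $\sum|h_i|^2\le C\varepsilon^{-8}$. We obtain a function
$$\hat F(\xi,y)=\sum_i h_i(\xi)F_i(\xi,y)$$
of size $\exp(O(t^C))$, with $\partial_y\hat F=1$ and $|\hat F|\le\exp(-t^{b-C-4})$ along the graph.

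By the implicit function theorem, $\hat F$ vanishes on a graph $\phi_{2t}$ within $\exp(-t^{b-C-5})$ of $\phi_t$. Since $\hat F$ is negligible on $K$, the relevant points of $K$ lie within $e^{-(2t)^b}$ of the new graph. The losses in radius and in slope are summable, so the induction is complete.

The graphs converge to an analytic curve containing a neighbourhood of $x$ in $K$. This contradicts Lemma 3.2 and proves Proposition 2.2. ∎

### 5.5. Proof of Lemma 2.3

Let $z$ be a transitive interior point and put $\rho=\dim\mathfrak c^k_{\mathbb C}(z)$. By multilinearity there are logarithms $V,V'\in\mathcal V(t,\delta)$, of elements $\gamma,\gamma'$, such that $\det(V,V')(z)$ is substantial.

Let $F$ be a minor of order $\rho+1$ of the $k$-jets of some core fields. Conjugates of core fields by $\gamma^p\gamma'^q$, with $|p|,|q|\le Q$, are core fields. So $F$ is uniformly negligible at the points $\gamma^p\gamma'^qz$.

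Put $\Psi(p,q)=\exp(pV)\exp(qV')z$. By interpolation, $F\circ\Psi$ is negligible on the real square $[-1,1]^2$. By the two-constants theorem it is negligible on the unit bidisc. The image of this bidisc contains a ball of substantial radius, so $F$ is negligible on $B$.

Hence $\dim\mathfrak c^k_{\mathbb C}\le\rho$ everywhere. Exchanging the roles of two transitive points gives equality. ∎

## 6. Proofs of Propositions 2.6 and 2.7

### 6.1. Outline

In both alternatives we exhibit an invariant object that $\mathfrak h$ is too large to preserve. In Alternative 3 it is the measure $m$. In Alternative 2 it is the curvature of a leafwise Poincaré metric. The next lemma allows us to test these objects against $\mathfrak h$.

**Lemma 6.1.** *Let $\pi$ be a real linear map on $1$-jets, in any holomorphic coordinates. Suppose that $\mathfrak c^1$ and $\pi\mathfrak c^1$ have constant dimensions on a compact set $K$ containing $x$. Put $\mathfrak n=\mathfrak c^1\cap\ker\pi$.*

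*There are core fields $W^k$ and a moderate real-analytic function $\Delta\ge0$, with $\Delta(x)$ substantial, that have the following property. For each $L\in\mathfrak n(x)$ there are moderate real-analytic functions $c_k$ such that, uniformly on $K$, the jet $u(z)=\sum c_k(z)\,j^1W^k(z)$ is at negligible distance from $\mathfrak n(z)$, and*
$$|u(z)-\Delta(z)L|\le\Delta(z)\operatorname{dist}(L,\mathfrak n(z))+\text{negligible}.$$

*Proof.* Choose $W^1,\dots,W^r$ whose jets at $x$ approximate a basis of $\mathfrak c^1(x)$, where the first $d$ basis vectors map to a basis of $\pi\mathfrak c^1(x)$. Let $\Delta_0$ be the Gram determinant of $\pi j^1W^1,\dots,\pi j^1W^d$.

For $k>d$ put
$$u_k=\Delta_0\,j^1W^k-\sum_{i\le d}b_{ki}\,j^1W^i,$$
where the $b_{ki}/\Delta_0$ are the coefficients of the orthogonal projection of $\pi j^1W^k$ on the span of those $d$ vectors. The $b_{ki}$ are polynomials in the jets. The number $|\pi u_k|^2$ is $\Delta_0$ times a Gram determinant of order $d+1$, so it is negligible on $K$. Thus $u_k(z)$ is within a negligible distance $\eta$ of $\mathfrak n(z)$.

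Let $\Delta$ be the Gram determinant of the $u_k$. Let $u$ be $\Delta$ times the orthogonal projection of $L$ on their span. Both are polynomials in the jets. Where $\Delta\ge\sqrt\eta$, this span is at negligible distance from $\mathfrak n(z)$. Elsewhere $u$ and $\Delta L$ are both negligible. ∎

Note that $\mathfrak n$ is continuous on $K$. Also $\Delta\ge\Delta(x)/2$ on a ball of substantial radius about $x$.

### 6.2. Proof of Proposition 2.7

A subgroup of $SL_2(\mathbb C)$ that preserves a probability measure on $\mathbb P^1$ is relatively compact, or preserves a set of at most two points [Fu]. By Lemma 2.5, the connected group generated by $\mathfrak h(x)$ therefore preserves no such measure. By the Hahn–Banach theorem there are $L_i\in\mathfrak h(x)$ and real-analytic functions $f_i$ on $\mathbb P^1$ with
$$\sum_iL_if_i\ge2.$$

Apply Lemma 6.1 to each $L_i$, with $\pi$ the value of the jet. We get functions $c_{ik}$ and jets $u_i$. Let $\chi$ be a Gevrey cutoff equal to $1$ near $x$. If its support is small enough, then $\sum u_if_i\ge\Delta-\text{negligible}$ over $\operatorname{supp}\chi\cap\operatorname{supp}\nu$. Here $u_i$ acts on $\mathbb P^1$ through its linear part.

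Put $e_i=\sum_kW^k(c_{ik})$, and lift the $W^k$ to $\mathbb P(TB)=B\times\mathbb P^1$. The value of $u_i$ is negligible on $K$. So, over $K$, for $\psi$ equal to $\chi^2$ or $\chi^2e_i$ and for a fixed real-analytic $f$ on $\mathbb P^1$,
$$\sum_kW^k(c_{ik}\psi f)=e_i\psi f+\psi\,u_if+\text{negligible}.$$
By Lemma 3.5, the integral of this expression against $m$ is negligible.

Taking $\psi=\chi^2e_i$ and $f=1$ shows that $\int\chi^2e_i^2\,d\nu$ is negligible. Now take $\psi=\chi^2$ and $f=f_i$, apply the Cauchy–Schwarz inequality, and sum over $i$. We find that $\int\chi^2\Delta\,d\nu$ is negligible. But balls of substantial radius about $x$ have substantial measure, so this integral is substantial. ∎

### 6.3. Proof of Proposition 2.6

**An invariant foliation.** Choose a small open set $O$ of transitive points on which $\mathfrak c^0$ and $\mathfrak c^1$ have constant dimensions. We claim that $\mathfrak c^1_{\mathbb C}$ is holomorphic on $O$.

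Fix $z\in O$ and core fields whose jets approximate a complex basis of $\mathfrak c^1_{\mathbb C}(z)$. Their span defines a bounded holomorphic map $g_t$, from a ball of radius $e^{-t^C}$ about $z$ to a chart of the Grassmannian. This map differs negligibly from $\mathfrak c^1_{\mathbb C}$. By the Cauchy estimates, $Dg_t(z)$ converges. Compare $\mathfrak c^1_{\mathbb C}$ with $g_t$ at distance $e^{-4t^C}$ from $z$. This shows that the limit of $Dg_t(z)$ is a complex derivative of $\mathfrak c^1_{\mathbb C}$ at $z$, and proves the claim.

The kernel of $\mathfrak c^1_{\mathbb C}\to\mathfrak c^0_{\mathbb C}$ is a subalgebra of $\mathfrak{sl}_2(\mathbb C)$ of dimension $1$ or $2$. It has one or two invariant lines. After shrinking $O$, one of these lines defines a holomorphic foliation. This foliation is preserved by $\mathfrak h$, and by all elements of $\Gamma$ close enough to the identity.

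Take Darboux coordinates on a bidisc $O$ in which the leaves are $x=\text{const}$. Such elements of $\Gamma$ have the form
$$(x,y)\mapsto\big(\phi(x),\ y/\phi'(x)+\beta(x)\big).$$

For $p=(x_0,y_0)$, let $\Sigma_p$ be the Riemann domain over $\mathbb C$ given by the maximal analytic continuation of $y\mapsto(x_0,y)\in X$. Let $\lambda(p)|dy|$ be its Kobayashi metric at $p$. This leafwise metric is invariant and locally bounded above.

**Lemma 6.2.** *The function $\lambda$ is Borel. On some smaller bidisc, $\lambda\ge c>0$ almost everywhere.*

*Proof.* Let $f$ be a polynomial with coefficients in $\mathbb Q(i)$ and $f(0)=0$. Let $K_{M,f}$ be the set of $p$ such that the germ
$$(\zeta,w)\mapsto(x_0,\ y_0+f(\zeta)+w)$$
extends holomorphically to $\{|\zeta|<1,\ |w|<1/M\}$, with values in $X$ and differential bounded by $M$. This set is closed. The number $\lambda(p)$ is the infimum of $1/|f'(0)|$ over the pairs $(M,f)$ with $p\in K_{M,f}$. So $\lambda$ is Borel.

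Choose a linear map $\Theta$ from $H^{1,1}(X;\mathbb R)$ to smooth representatives, with $\Theta[\kappa]=\kappa$. For a generator $s$, the form $s^*\Theta(\alpha)-\Theta(s^*\alpha)$ has a potential of size $O(\|\alpha\|)$. Summing along a word and using (2.1) gives
$$\frac{\gamma^*\kappa}{d(\gamma)}=\Theta(\alpha_\gamma)+dd^cv_\gamma,\qquad|v_\gamma|\le C,$$
where $\alpha_\gamma$ is the class of the left side.

Take a subsequence $\gamma_n$ of $(a_n)$ along which $\alpha_{\gamma_n}$ converges to a nef isotropic class $\alpha$. One of $a_0,b_0$, say $g$, moves the ray through $\alpha$. The elements $\gamma'_n=g^{-1}\gamma_ng$ also tend to the identity on $O$, and their limit class $\alpha'$ is not proportional to $\alpha$.

By the Hodge index theorem, $\alpha+\alpha'$ is big. By Kodaira's lemma there is a quasi-plurisubharmonic function $\psi\le0$, locally bounded off a curve, with
$$\Theta(\alpha+\alpha')+dd^c\psi\ge2\varepsilon\kappa.$$
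Shrink $O$ so that $\psi$ is bounded on it.

Both sequences tend to the identity in the $C^1$ topology. So for almost every $p\in K_{M,f}$, we have $\gamma_np\in K_{M,f}$ and $\gamma'_{n'}p\in K_{M,f}$ for infinitely many $n$ and $n'$. Let $F$ be the restriction to $w=0$ of the extension at $p$.

The disc $\gamma_n\circ F$ is obtained from the extension at $\gamma_np$ by putting $w=(\ell_n-1)f(\zeta)$, where $\ell_n\to1$ is the derivative of $\gamma_n$ along the leaf. So these discs have bounded derivatives, and likewise for $\gamma'_{n'}$. The function $v=(\psi-v_{\gamma_n}-v_{\gamma'_{n'}})\circ F$ satisfies
$$v\le C,\qquad v(0)\ge-C,\qquad dd^cv\ge\varepsilon F^*\kappa-o(1).$$
Jensen's formula gives
$$\int_{|\zeta|<1}\log\frac1{|\zeta|}\,F^*\kappa\le C,$$
with $C$ independent of $p$, $M$ and $f$.

Hence $F$ has arbitrarily small area on a small enough disc, whose radius can be fixed uniformly. Holomorphic discs of small enough area in a compact manifold have bounded derivative at the centre [MS, Lemma 4.3.1]. So $|f'(0)|\le C$, as required. ∎

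**The contradiction.** The current $S=i\partial\bar\partial\log\lambda$ has finite order. It is invariant, because $\log|\phi'|$ is pluriharmonic. On almost every leaf $\lambda$ is a Poincaré metric. Therefore the component $S_{y\bar y}$ is a bounded function, and $S_{y\bar y}\ge c>0$.

Let $\pi_1$ be the value of a $1$-jet, and let $\pi_2=(\pi_1,\partial_yW^y)$. Shrink $O$ so that both have constant rank on $\mathfrak c^1$, and fix $p\in O$. By Lemma 2.5, $\mathfrak h(p)$ contains a matrix $L$ of one of two kinds:

- its eigenvalue on $\partial_y$ has non-zero real part; or
- it is a non-zero nilpotent.

Indeed, otherwise $\mathfrak h(p)$ is spanned by at most one elliptic element, and so it preserves a metric.

Apply Lemma 6.1 on a closed ball about $p$, using $\pi_1$ in the first case and $\pi_2$ in the second. By Lemma 3.5, the current $\sum c_k\mathcal L_{W^k}S$ is negligible when tested against Gevrey forms. It depends on the fields only through $u$. The components of $u$ that vanish on $\mathfrak n$ are negligible on an open set, and hence so are their derivatives.

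In the first case, the $y\bar y$ component of this current reduces to $2\operatorname{Re}(u^y_y)\,S_{y\bar y}$. In the second case, the $x\bar y$ component reduces to $u^y_x\,S_{y\bar y}$. Here $u^y_y$ and $u^y_x$ are the entries of $u$ corresponding to $\partial_yW^y$ and $\partial_xW^y$.

Near $p$, the coefficient of $S_{y\bar y}$ equals $\Delta$ times a number close to a fixed non-zero constant, up to a negligible error. So $\int\chi\Delta\,S_{y\bar y}$ is negligible for a cutoff $\chi\ge0$ with small support, equal to $1$ near $p$. Since $S_{y\bar y}\ge c$, this integral is substantial. ∎

## 7. Proof of Proposition 2.4

### 7.1. Outline

We first show that the small elements of $\Gamma$ lie in a local Lie group. The finite invariant measure forces the perfect part of their closure to be $SU(2)$. This gives a domain on which a free subgroup is equicontinuous. We then apply Lemma 3.1 on the boundary of this domain and extend the action of $SU(2)$ across the boundary, which is a contradiction.

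### 7.2. A local Lie group

Let $r=\rho_k=\rho_{k+1}$. Choose complex combinations $U^1,\dots,U^r$ of core fields whose $k$-jets at $x$ approximate a basis of $\mathfrak c^k_{\mathbb C}(x)$, with negligible error. Let $W$ be a complex combination of core fields whose $k$-jet at $x$ is negligible. We claim that $W$ is negligible on $B$.

By Lemma 2.3 and Cramer's rule, on a ball of substantial radius about $x$ we have
$$j^{k+1}W=\sum_i h_i\,j^{k+1}U^i+\text{negligible},$$
with $h_i$ holomorphic and moderate. Differentiate the corresponding relation for $k$-jets and subtract. This shows that $\sum dh_i\otimes j^kU^i$ is negligible, and hence so is each $dh_i$. Since $h_i(x)$ is negligible, $W$ is negligible on a ball of substantial radius. The claim follows.

In particular, $U^i_s-U^i_t$ is negligible for $s\in[t,2t]$. So the $U^i_t$ converge to holomorphic fields on the interior of $B$. Their complex span $\mathfrak g$ approximates every core field with negligible error. It is a Lie algebra, it is transitive at $x$, and it is perfect by Proposition 2.1(b). Elements of $\Gamma$ close enough to the identity on a given $B_\delta$ normalize $\mathfrak g$.

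Since $\mathfrak g$ is transitive and finite-dimensional, a neighbourhood of $x$ is a local homogeneous space. A map near the identity that normalizes $\mathfrak g$ is determined by the image of $x$ and by the automorphism it induces on $\mathfrak g$. These maps therefore form a local Lie group acting near $x$.

By Cartan's theorem, the closure of the elements of $\Gamma$ in this local group is a local Lie subgroup. Let $\mathfrak s$ be its Lie algebra, a real algebra of divergence-free fields near $x$. Let $\mathfrak p$ be the last term of its derived series, and let $\mathfrak p_{\mathbb C}$ be the complex span of $\mathfrak p$.

By the remark after Lemma 3.4, $\mathfrak g$ lies in the complex span of $\mathfrak s$. Since $\mathfrak g$ is perfect, it lies in $\mathfrak p_{\mathbb C}$. So $\mathfrak p_{\mathbb C}$ is transitive on a small neighbourhood $O$ of $x$.

### 7.3. Continuation of the action

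Let $G_0$ be the simply connected Lie group with Lie algebra $\mathfrak s$, and let $\Phi_g$ denote its local action. Let $\hat\Gamma\subset\Gamma\times G_0$ be generated by the pairs $(\gamma,g)$ such that $g$ is near $1$ and $\gamma=\Phi_g$ on $O$. Its projection to $G_0$ is dense.

Fix $z\in O$. We claim that the germ of $\Phi$ at $(1,z)$ continues analytically along every path in $G_0\times\{z\}$.

Give $G_0$ a left-invariant metric. For $g$ near $1$, let $R(g)$ be the infimum of the lengths of the paths from $g$ along which continuation fails. For each generator $(\gamma,g_0)$ we have
$$\Phi_{g_0g}=\gamma\circ\Phi_g.\tag{7.1}$$
So $R(g_0)=R(1)$. Since $R$ is $1$-Lipschitz, it is constant near $1$. If it were finite, it would decrease along a nearly shortest path of failure. This proves the claim.

By the monodromy theorem we get a germ $\Phi_g$ at $z$ for every $g\in G_0$, and (7.1) holds for all $(\gamma,g_0)\in\hat\Gamma$. In particular, whenever $(\gamma,g)\in\hat\Gamma$ and $g$ is near $1$, the map $\gamma$ agrees with the local action of $g$ on $O$.

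Now let $(\gamma,g)\in\hat\Gamma$ be arbitrary, with $z$ and $\gamma z$ in $O$. Apply the last statement to the pairs $(b,h)\in\hat\Gamma$ with $h$ near $1$, and to their conjugates by $(\gamma,g)$. It gives
$$\gamma_*Y=\operatorname{Ad}(g)Y\quad\text{near }\gamma z,\qquad Y\in\mathfrak s.$$

Let $\iota(z)\subset\mathfrak p_{\mathbb C}$ be the subalgebra of fields vanishing at $z$. Then $\iota(\gamma z)=\operatorname{Ad}(g)\iota(z)$. So $\iota$ extends equivariantly to the $\hat\Gamma$-saturation of $O$. It pushes $\nu$ to a finite $G_0$-invariant measure on a Grassmannian, whose support contains $\iota:=\iota(x)$.

Orbits of a unipotent flow on a Grassmannian converge to fixed points. By Poincaré recurrence, as in Furstenberg's proof of the Borel density theorem [Fu], we conclude that
$$[Y,\iota]\subset\iota\quad\text{for every ad-nilpotent }Y\in\mathfrak p.\tag{7.2}$$

### 7.4. The algebra $\mathfrak p$ is $\mathfrak{su}(2)$

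Suppose that $\mathfrak p$ has a non-zero abelian ideal $\mathfrak a$. By transitivity, the complex span of $\mathfrak a$ has constant rank near $x$, equal to $1$ or $2$.

If the rank is $2$, this span consists of the translations in suitable coordinates. By (7.2), $\iota$ commutes with them, so $\iota=0$. This is impossible, since $\mathfrak p_{\mathbb C}$ is perfect.

If the rank is $1$, then $\mathfrak a$ consists of fields $\beta(x)\partial_y$ in suitable Darboux coordinates. The algebra $\mathfrak p_{\mathbb C}$ induces a perfect, transitive, finite-dimensional algebra in the variable $x$. By Lie's theorem on such algebras, we may take it to be $\langle\partial_x,x\partial_x,x^2\partial_x\rangle$. The element $x^2\partial_x$ acts by $\beta\mapsto(x^2\beta)'$. It must have a kernel on a finite-dimensional $\mathfrak{sl}_2$-module, but it has none on holomorphic germs.

So $\mathfrak p$ is semisimple. A divergence-free algebra of rank one is abelian, so each simple ideal of $\mathfrak p_{\mathbb C}$ is transitive. The centralizer of a transitive algebra has dimension at most $2$. Hence $\mathfrak p_{\mathbb C}$ is simple.

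If $\mathfrak p$ were not compact, its ad-nilpotent elements would span $\mathfrak p_{\mathbb C}$ over $\mathbb C$. By (7.2), $\iota$ would be an ideal of codimension $2$, which is impossible. So $\mathfrak p$ is compact.

The only simple complex Lie algebras with a subalgebra of codimension $2$ are $\mathfrak{sl}_2$ and $\mathfrak{sl}_3$. In $\mathfrak{sl}_3$ such a subalgebra is parabolic, and its isotropy representation is not trace free. Therefore $\mathfrak p=\mathfrak{su}(2)$.

### 7.5. The boundary of the domain of equicontinuity

For large $n$, the commutators $a_n,b_n$ lie in $\exp\mathfrak p$. Fix such an $n$, and put $\Gamma_1=\langle a_n,b_n\rangle$ and $G=SU(2)$. By (7.1) there is a homomorphism $\rho:\Gamma_1\to G$ with $\gamma=\Phi_{\rho(\gamma)}$ near $x$. It is injective, so its image is dense. Since $G$ is compact, $\Gamma_1$ is equicontinuous near $x$.

Let $U$ be the connected component containing $x$ of the set of points near which $\Gamma_1$ is equicontinuous. By normality and uniqueness of analytic continuation, each $\Phi_g$ extends to $U$, continuously in $g$. By Hurwitz's theorem it is a local biholomorphism.

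By (7.1), $\Gamma_1$ is equicontinuous near $\Phi_g(U)$. As $G$ is connected, it follows that $\Phi_g(U)\subset U$. So $G$ acts on $U$, and $\mathfrak{su}(2)$ acts by holomorphic vector fields. We have $U\ne X$, because $\Gamma_1$ acts on cohomology with infinite image.

Take points of $\mathbb P(TU)$ whose projections converge to $\partial U$, and average them over $G$. Their orbits leave every compact subset of $U$. A weak limit is therefore a $\Gamma_1$-invariant probability measure lying over $\partial U$. By Lemma 3.1, there is a ball $B'$ centred at a point $p\in\partial U$ that is good for $\Gamma_1$.

Starting from the corresponding pair, iterate the rule
$$(a,b)\mapsto\big([a,b],\ [a,[a,b]]\big).$$
The $n$-th pair does not commute, and it is $e^{-2^n}$-close to the identity on $B'_{1/2}$. Fix a small closed ball $O'\subset U$ very near $p$. The pairs converge to the identity on $O'$, so their images in $G$ approach the centre. Being commutators, they tend to $1$.

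For small $Y,Y'\in\mathfrak{su}(2)\cong\mathbb R^3$, the commutator of $\exp Y$ and $\exp Y'$ has logarithm $Y\times Y'$, up to a relative error $O(|Y|+|Y'|)$. So, for large $n$, the $n$-th pair and its commutator have nearly orthogonal logarithms in $\mathfrak{su}(2)$, of norms at least $e^{-C3^n}$. With $t=2^n$, these three logarithms form a basis with substantial determinant.

The same three elements have logarithms on $B'_{1/4}$, in the sense of Section 2.2. By the remark after Lemma 3.4, the two kinds of logarithm agree on $O'$ up to a negligible error, after we shrink $O'$ once.

Hence each $Y\in\mathfrak{su}(2)$ is approximated on $O'$, with negligible error, by moderate holomorphic fields $Y_n$ on $B'_{1/4}$. The differences $Y_{n+1}-Y_n$ are negligible on $O'$, and therefore on $B'$. So $Y|_{O'}$ extends holomorphically to the interior of $B'$.

These extensions generate a local action $\Psi_h$, for $h$ near $1$ in $G$, on the ball $B''$ of half the radius. Since $\rho(\Gamma_1)$ is dense in the compact group $G$, there are finitely many $\gamma_i\in\Gamma_1$ such that every $\rho(\gamma)$ equals some $\rho(\gamma_i)h$ with $h$ near $1$. Then $\gamma=\gamma_i\circ\Psi_h$ on an open subset of $O'$, and hence on $B''$.

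So $\Gamma_1$ is equicontinuous near $p$. This contradicts $p\in\partial U$, and proves Proposition 2.4. ∎

## References

[BEFR] A. Brown, A. Eskin, S. Filip, F. Rodriguez Hertz, *Measure rigidity for generalized u-Gibbs states and stationary measures via the factorization method*, arXiv:2502.14042.

[BPR] S. Basu, R. Pollack, M.-F. Roy, *Algorithms in Real Algebraic Geometry*, 2nd ed., Springer, 2006.

[CD1] S. Cantat, R. Dujardin, *Random dynamics on real and complex projective surfaces*, arXiv:2006.04394.

[CD2] S. Cantat, R. Dujardin, *Invariant measures for large automorphism groups of projective surfaces*, arXiv:2110.04213.

[CD3] S. Cantat, R. Dujardin, *Hyperbolicity for large automorphism groups of projective surfaces*, arXiv:2211.02418.

[CD4] S. Cantat, R. Dujardin, *Dynamics of automorphism groups of projective surfaces: classification, examples and outlook*, arXiv:2310.01303.

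[Cr] H. Crauel, *Non-Markovian invariant measures are hyperbolic*, Stochastic Process. Appl. 45 (1993).

[Fu] H. Furstenberg, *A note on Borel's density theorem*, Proc. Amer. Math. Soc. 55 (1976).

[Gh] É. Ghys, *Sur les groupes engendrés par des difféomorphismes proches de l'identité*, Bol. Soc. Brasil. Mat. 24 (1993).

[GV] V. Gelfreich, A. Vieiro, *On exponentially accurate approximation of a near the identity map by an autonomous flow*, arXiv:2411.03188.

[HKR] S. Hurtado, A. Kocsard, F. Rodríguez Hertz, *The Burnside problem for $\mathrm{Diff}_\omega(\mathbb S^2)$*, Duke Math. J. 169 (2020).

[LR] F. Loray, J. Rebelo, *Minimal, rigid foliations by curves on $\mathbb{CP}^n$*, J. Eur. Math. Soc. 5 (2003).

[MS] D. McDuff, D. Salamon, *J-holomorphic Curves and Symplectic Topology*, 2nd ed., Amer. Math. Soc., 2012.

[Na] I. Nakai, *Separatrices for non solvable dynamics on $(\mathbb C,0)$*, Ann. Inst. Fourier 44 (1994).

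[Ne] A. Neishtadt, *The separation of motions in systems with rapidly rotating phase*, J. Appl. Math. Mech. 48 (1984).

[Ro] M. Roda, *Classifying hyperbolic ergodic stationary measures on compact complex surfaces with large automorphism groups*, arXiv:2410.18350.

[RR] J. Rebelo, R. Roeder, *Dynamics of groups of automorphisms of character varieties and Fatou/Julia decomposition for Painlevé 6*, arXiv:2104.09256.

[SS] I. Singer, S. Sternberg, *The infinite groups of Lie and Cartan, I*, J. Analyse Math. 15 (1965).

[To] V. Tolokonnikov, *Estimates in the Carleson corona theorem, ideals of the algebra $H^\infty$, a problem of Sz.-Nagy*, Zap. Nauchn. Sem. LOMI 113 (1981).
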